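\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\inte}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Degrees of maps of finite distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $\pi_1$-surjective map of degree $d\ge1$ between closed oriented $n$-manifolds, $n\ge3$, is homotopic to a Lipschitz map $f$ with $J_f>0$ almost everywhere and $J_f^{-q}\in L^1$ for all $0<q<d$. In particular, its distortion $K_f$ is in $L^p$ for all $p<d$. The fibers of $f$ are finite sets or graphs, and $f$ is monotone if $d=1$. We also show that at $q=d$ the cup length inequality of Berstein and Edmonds, known for branched coverings, becomes valid. Consequently the exponent $d$ is sharp for the Jacobian whenever $d<n$, and for the distortion whenever $d+1$ divides $n$.
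\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $N$ be connected oriented Riemannian manifolds without boundary, of the same dimension $n\ge3$. Domains in $\R^n$ are included. A continuous map $f\in W^{1,n}_\loc(M,N)$ has \emph{finite distortion} if
\[
	\abs{Df}^n\le K J_f\quad\text{almost everywhere}
\]
for some finite measurable function $K\ge1$. The least such function is the \emph{outer distortion} $K_f$. Nonlinear elasticity measures the degeneracy of an orientation preserving map by the \emph{neohookean energy}
\begin{equation}\label{eq:neo}
	\int \bigl(\abs{Df}^s+J_f^{-q}\bigr).
\end{equation}
When this is finite, H\"older's inequality gives $K_f\in L^p$ with $1/p=n/s+1/q$. We refer to \cite{HKbook} for the general theory.

The topology of these maps is well understood when $K_f\in L^{n-1}_\loc$. A proper non-constant map is then discrete and open \cite{HK}, so it is a branched covering. Branched coverings obey strong global restrictions. For instance, Berstein and Edmonds \cite{BE1} proved that a branched covering of the sphere $\S^n$ by the torus $\T^n$ has at least $n$ sheets. Below the exponent $n-1$ a map can collapse continua. Kangasniemi and Onninen \cite{KO} asked how much topology survives in this range. They studied the homology of the fibers of \emph{monotone} maps, that is, maps whose fibers are connected.

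Such maps have degree one. Here we allow any degree, and ask which homotopy classes contain a map with a given integrability of $K_f$ or $J_f^{-1}$. It turns out that the relevant exponent is the degree itself.

\subsection{Maps with looped fibers}

Our main result says that there is no obstruction below this exponent.

\begin{thm}\label{thm:main}
Let $M$ and $N$ be closed. Let $F\colon M\to N$ be a continuous map of degree $d\ge1$ which is surjective on fundamental groups. Then $F$ is homotopic to a map $f$ with the following properties.
\begin{itemize}
	\item The map $f$ is Lipschitz, and $J_f>0$ almost everywhere.
	\item We have $J_f^{-q}\in L^1(M)$ for all $0<q<d$. Hence $K_f\in L^p(M)$ for all $p<d$.
	\item Each fiber is a set of at most $d$ points or a connected finite graph. The points with an infinite fiber lie in a polyhedron of dimension at most $n-d-1$.
	\item If $d\ge n$, then $f$ is a piecewise linear branched covering.
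\end{itemize}
\end{thm}

A general map of positive degree lifts to a $\pi_1$-surjective map into a finite cover of $N$, and the theorem applies to this lift.

Our concern is the range $d<n$. For $d=1$ the closest earlier result is topological: Walsh \cite{Wa} proved that $\pi_1$-surjective maps of manifolds of dimension at least three are homotopic to monotone maps. The case $d\ge n$ is a piecewise linear statement. For $n=3$ it is due to Hilden \cite{Hi}, Montesinos \cite{Mo} and Edmonds \cite{Ed}, and for $N=\S^4$ to Piergallini \cite{Pi}. We need a relative form of it in every dimension up to $d$. We know no reference for this, so we prove it in Section~\ref{sec:covers}.

\subsection{Cohomological obstructions}

For $1\le k\le n$, let $\ell_k(M)$ be the largest $\ell$ for which there are smooth closed forms $\omega_1,\dots,\omega_\ell$ on $M$, each of degree at least $k$ and one of them compactly supported, with $\int_M\omega_1\wedge\dots\wedge\omega_\ell\ne0$. If $M$ is closed, then $\ell_1(M)$ is its real cup length. We have $\ell_k(\T^n)=\lfloor n/k\rfloor$, while $\ell_k=1$ for spheres and balls. The inequality of Berstein and Edmonds says that $\ell_1(M)\le d\,\ell_1(N)$ for a branched covering of degree $d$ between closed manifolds. We extend it to maps which need be neither discrete nor open.

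\begin{thm}\label{thm:obs}
Let $f\colon M\to N$ be a proper map of finite distortion and of degree $d\ge1$.
\begin{enumerate}
	\item[(a)] Suppose that $J_f>0$ almost everywhere, $\abs{Df}\in L^s_\loc$ and $J_f^{-q}\in L^1_\loc$, where $n<s\le\infty$, $0<q<\infty$ and
	\[
		\frac ns+\frac1q\le\frac1d .
	\]
	Then $\ell_1(M)\le d\,\ell_1(N)$.
	\item[(b)] Suppose that $K_f\in L^{(n-k)/k}_\loc$, where $k\in\{1,\dots,n-1\}$. Then $\ell_k(M)\le d\,\ell_k(N)$.
\end{enumerate}
\end{thm}

The two theorems match.

\begin{cor}\label{cor:torus}
For every $n\ge3$ and $q>0$, the least degree of a Lipschitz map $f\colon\T^n\to\S^n$ with $J_f>0$ almost everywhere and $J_f^{-q}\in L^1$ is
\[
	\min\bigl(\lfloor q\rfloor+1,\;n\bigr).
\]
If $p>0$ and $\lfloor p\rfloor+1$ divides $n$, then the least positive degree of a map $\T^n\to\S^n$ of finite distortion with $K_f\in L^p$ is $\lfloor p\rfloor+1$. In both cases, every closed $M$ admits a map to $\S^n$ of that degree and integrability.
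\end{cor}

For the distortion in the remaining dimensions, our bounds do not meet. Let $d<n$, and let $p(n,d)$ be the supremum of those $p$ for which some map $\T^n\to\S^n$ of degree $d$ has $K_f\in L^p$. Theorems \ref{thm:main} and \ref{thm:obs} give
\[
	d\le p(n,d)\le \frac{n}{\lfloor n/(d+1)\rfloor}-1 .
\]
The upper bound tends to $d$ as $n\to\infty$.

\begin{qu}
What is $p(n,d)$ when $d+1$ does not divide $n$?
\end{qu}

\subsection{Connections to monotone maps}

A map of degree one is always $\pi_1$-surjective. By Theorem \ref{thm:main}, it is therefore homotopic to a monotone Lipschitz map with finite energy \eqref{eq:neo} for all $q<1$. Such a map can destroy any amount of homology. At $q=1$ this stops, even locally.

\begin{cor}\label{cor:mono}
Let $f\colon\Omega\to\Omega'$ be a proper map of finite distortion and of degree one between domains in $\R^n$, and let $B\subset\Omega'$ be an open ball. If $J_f>0$ almost everywhere and the energy \eqref{eq:neo} is finite with $n/s+1/q\le1$, then $f^{-1}B$ has the real homology of a point. If instead $K_f\in L^{(n-k)/k}_\loc$ with $1\le k\le n/2$, then $H_j(f^{-1}B;\R)=0$ for $k\le j\le n-k$.
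\end{cor}

Our construction also gives a version of the example of Bing \cite{Bi} with better integrability than the one in \cite[Theorem 1.2]{KO}, which has $K_h\in L^p_\loc$ only for $p<1/2$.

\begin{prop}\label{prop:ex}
There is a proper, monotone, locally Lipschitz surjection $h\colon\R^3\to\R^3$ with $J_h>0$ almost everywhere and $J_h^{-q}\in L^1_\loc$ for all $0<q<1$, such that one fiber of $h$ is a tame circle.
\end{prop}

This contradicts the case $n=3$ of Theorem 1.3 and Corollary 1.5 in the arXiv version of \cite{KO}, which exclude such a fiber when $K_h\in L^{1/2}_\loc$. The gap is in the proof of Lemma 2.6 there. It pushes a test form of degree $n-k$ forward into $L^{n/(n-k)}$. That step needs $K_f\in L^{k/(n-k)}$, which is not among the hypotheses. We do not use these results.

\subsection{Idea of the proofs}

For Theorem \ref{thm:obs} we push differential forms forward, as in \cite{KO}. If almost every fiber has $d$ points, then the push-forwards of the products of $d+1$ forms satisfy a pointwise identity. This is the Frobenius identity used for branched coverings by Buchstaber and Rees \cite{BR} and by Gugnin \cite{Gu}. Our hypotheses are what H\"older's inequality needs to carry the identity over to cohomology.

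For Theorem \ref{thm:main} we divide $N$ into cells, and deform $F$ until the preimage of each cell of dimension at least two is a connected $1$-handlebody. The resulting decomposition of $M$ resembles the multisections of \cite{RT,BCGM}. We then define $f$ cell by cell. Over a cell of dimension $k\le d$ there are enough sheets to build a branched covering. Over a cell of dimension $k>d$ we collapse the spine of the handlebody to a point. The Jacobian then vanishes to first order along a graph of codimension $k-1\ge d$, which accounts for the exponent.

\section{Differential forms and the proof of Theorem \ref{thm:obs}}

Let $f$ be as in Theorem \ref{thm:obs}. In case (a) we put $k=1$.

A map of finite distortion in $W^{1,n}_\loc$ sends null sets to null sets \cite[Theorem 4.5]{HKbook}. The degree formula and the area formula therefore show that almost every $y\in N$ has exactly $d$ preimages, and that $Df$ is invertible at each of them. We also have $J_f>0$ almost everywhere. In case (b) this follows from \cite[Theorem 4.13]{HKbook}, which says that a non-constant map of essentially bounded multiplicity with $K_f\in L^{1/(n-1)}_\loc$ has this property.

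For a smooth $j$-form $\omega$ on $M$, define almost everywhere
\[
	(f_*\omega)_y=\sum_{x\in f^{-1}\{y\}}\bigl(Df(x)^{-1}\bigr)^*\omega_x .
\]
If $\eta$ is a smooth form on $N$, and $\omega$ or $\eta$ has compact support, then the area formula gives
\begin{equation}\label{eq:adj}
	\int_N f_*\omega\wedge\eta=\int_M\omega\wedge f^*\eta .
\end{equation}
Pull-back by a continuous $W^{1,n}_\loc$-map commutes with the exterior derivative on smooth forms, and induces the usual map in cohomology. Hence, if $\omega$ is closed, then $f_*\omega$ is weakly closed and represents $f_![\omega]$. Here $f_!$ is the Gysin map, defined by Poincar\'e duality. Since $f$ is proper, all of this also holds with compact supports.

\begin{lemma}\label{lem:prod}
Let $\omega_1,\dots,\omega_r$, $r\le d+1$, be smooth closed forms on $M$, one of them compactly supported. Suppose that their degrees $j_i$ are at least $k$ and add up to $n$. Then
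\[
	\int_N f_*\omega_1\wedge\dots\wedge f_*\omega_r=\int_N f_![\omega_1]\cdots f_![\omega_r].
\]
\end{lemma}

\begin{proof}
The $j$th exterior power of $Df^{-1}$ has norm at most $\abs{Df}^{n-j}/J_f$. For a smooth $j$-form $\omega$, a compact set $E\subset N$ and $t\ge1$, we thus have
\begin{equation}\label{eq:push}
	\int_E\abs{f_*\omega}^t\le C\int_{f^{-1}E}\abs{Df}^{t(n-j)}J_f^{1-t}.
\end{equation}
In case (b) take $t_i=n/j_i$. The integrand on the right is then $K_f^{(n-j_i)/j_i}$, which is integrable since $j_i\ge k$. In case (a) take
\[
	\frac1{t_i}=\frac{(n-j_i)/s+1/q}{1+1/q}.
\]
Then $t_i(n-j_i)/s+(t_i-1)/q=1$, so \eqref{eq:push} is finite by H\"older's inequality. Moreover,
\[
	\sum_i\frac1{t_i}=\frac{(r-1)(n/s+1/q)+1/q}{1+1/q}\le1 .
\]

In both cases $f_*\omega_i\in L^{t_i}_\loc$, with $t_i<\infty$ and $\sum_i1/t_i\le1$. De Rham regularization \cite{GT} approximates $f_*\omega_i$ in $L^{t_i}_\loc$ by smooth closed forms in the same class. If $\omega_i$ has compact support, these can be taken with supports in a fixed compact set. H\"older's inequality now gives the claim.
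\end{proof}

For a set $B$ of indices, let $\omega_B$ be the product of the $\omega_i$, $i\in B$, in increasing order. We use the same notation for cohomology classes.

\begin{lemma}\label{lem:frob}
Let $a_0,\dots,a_d$ be cohomology classes on $M$, one of them with compact support. Suppose that their degrees are at least $k$ and add up to $n$. Then $\int_N f_!(a_0\cdots a_d)$ is a linear combination of the numbers $\int_N\prod_{B\in\pi}f_!(a_B)$, where $\pi$ runs over the partitions of $\{0,\dots,d\}$ with at least two blocks.
\end{lemma}

\begin{proof}
Represent $a_i$ by a smooth form $\omega_i$. Let $x_1,\dots,x_d$ be the preimages of a typical point $y$, and put $w_i^c=(Df(x_c)^{-1})^*\omega_i$. Consider the terms
\[
	w_0^{c(0)}\wedge\dots\wedge w_d^{c(d)},\qquad c\colon\{0,\dots,d\}\to\{1,\dots,d\}.
\]
Their sum over those $c$ which are constant on the blocks of a partition $\pi$ is $\pm\bigwedge_{B\in\pi}f_*\omega_B$. Their sum over the injective $c$ is empty. M\"obius inversion on the lattice of partitions gives
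\[
	\sum_\pi\pm\prod_{B\in\pi}(\abs B-1)!\;\bigwedge_{B\in\pi}f_*\omega_B=0
\]
almost everywhere. The partition with one block has coefficient $\pm d!$. Integrate, and apply Lemma \ref{lem:prod} to each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Choose classes $a_1,\dots,a_\ell$ realizing $\ell=\ell_k(M)$. For a partition $\pi$ of $\{1,\dots,\ell\}$, put $I(\pi)=\int_N\prod_{B\in\pi}f_!(a_B)$. This is nonzero for the partition with one block. Choose $\pi$ with $I(\pi)\ne0$ and with as many blocks as possible.

Suppose that some block has more than $d$ elements. Split it into nonempty sets $B_0,\dots,B_d$, and let $b$ be the product of the classes $f_!(a_B)$ over the other blocks. Apply Lemma \ref{lem:frob} to $a_{B_0}f^*b,\ a_{B_1},\dots,a_{B_d}$. By the projection formula $f_!(a\,f^*b)=f_!(a)\,b$, it expresses $I(\pi)$ as a linear combination of the numbers $I(\pi')$ with $\pi'$ strictly finer than $\pi$. These vanish, a contradiction.

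Hence $\pi$ has at least $\ell/d$ blocks, and $\ell_k(N)\ge\ell/d$.
\end{proof}

\section{Branched coverings of the ball}\label{sec:covers}

In this section and the next we work in the piecewise linear category \cite{RS}. Manifolds are compact and oriented. We write $D^k$ for the cube $[-1,1]^k$, and $D_\sigma$ for the cell dual to a simplex $\sigma$.

Let $P$ and $Q$ be $k$-manifolds, with $Q$ connected. A map $f\colon P\to Q$ is a \emph{cover} if $f^{-1}\partial Q=\partial P$ and, in some triangulations, $f$ maps each $k$-simplex isomorphically onto a $k$-simplex, preserving orientation. The local degrees $i(x)\ge1$ add up to the degree on each fiber, and $i(x)=1$ exactly where $f$ is a local homeomorphism. The restriction of $f$ to $\partial P$ has the same local degrees. If $f$ is simplicial, then $f^{-1}D_\sigma$ is the disjoint union of the dual cells of the lifts of $\sigma$. Each of these covers $D_\sigma$, with degree equal to the value of $i$ on the interior of that lift.

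We count the sheets that take part in branching over $y$ by
\[
	\nu_f(y)=\sum\{\,i(x): f(x)=y,\ i(x)\ge2\,\}.
\]
We call $f$ \emph{generic} if $\{\nu_f\ge j\}$ has codimension at least $j$ in $Q$ for every $j\ge1$, and the same holds for the restriction to the boundary. In particular, $\nu_f\le k$.

Local degrees are unchanged by restriction to a boundary, and dual cells are transverse to subcomplexes. So a generic cover restricts to a generic cover over each dual cell. Also, a cover of a closed manifold which is generic over each top cell of a cell decomposition is generic.

The goal of this section is the following extension result.

\begin{prop}\label{prop:ext}
Let $W$ be a connected $k$-manifold, $k\ge2$, and let $g\colon\partial W\to\partial D^k$ be a generic cover of degree $d\ge k$. Then $g$ extends to a generic cover $W\to D^k$.
\end{prop}

The case $k=2$ is classical. If $\partial W$ has $b$ components, then the monodromy of $g$ is a product of $d+b-2$ transpositions which generate a transitive group. These define an extension of $g$, with simple branch points over distinct values, to a connected surface of genus zero. Each additional pair of equal transpositions raises the genus by one. The classification of surfaces completes the argument.

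For $k\ge3$ we start with too many sheets and remove them one at a time.

\subsection{Removing a sheet}

A coloring of the vertices of a complex is \emph{proper} if adjacent vertices have different colors. The next lemma is known; compare \cite{Iz}.

\begin{lemma}\label{lem:color}
Let $\Sigma$ be a triangulated $(j-1)$-sphere, $j\ge0$, properly colored from a set $C$ of at least $j+1$ colors. Then $\Sigma$ is the boundary, and a full subcomplex, of a triangulated $j$-ball to which the coloring extends as a proper coloring from $C$.
\end{lemma}

\begin{proof}
For $j=0$ take a point. For $j\ge1$, fix $c\in C$. By induction, the link of each vertex $w$ of color $c$ bounds a $(j-1)$-ball $B_w$ properly colored from $C\setminus\{c\}$. Replace the star of each such $w$ by $B_w$. This gives a sphere on which $c$ does not occur. Cone this sphere from a new vertex of color $c$, and attach the cones $w*B_w$ along the balls $B_w$.
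\end{proof}

For a cover $f\colon P\to D^k$, let $\hat f\colon\hat P\to\S^k$ be the map obtained by coning off $\partial D^k$ and each component of $\partial P$. The space $\hat P$ is a manifold except possibly at the cone points.

\begin{lemma}\label{lem:ball}
Let $k\ge3$, let $P$ be connected, and let $f\colon P\to D^k$ be a generic cover of degree at least $k+1$. Let $S$ be a component of $\partial P$ on which $f$ has degree one. Then there is a $k$-ball $U\subset\hat P$ with the following properties.
\begin{enumerate}
	\item[(i)] It contains the cone point of $S$ in its interior, and no other cone point.
	\item[(ii)] The map $\hat f$ is a local homeomorphism at each point of $U$, and is at most $(k+1)$-to-one on $U$.
	\item[(iii)] We have $\hat f(U)=\S^k$, and each point of $\hat f(\inte U)$ has exactly one preimage in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: disjoint lifts of cells.} Triangulate so that $f$ is simplicial. Call a lift of a simplex of $D^k$ \emph{admissible} if $i=1$ on its interior and it is not contained in $S$. A $j$-simplex has at least $j+1$ admissible lifts. Indeed, $\nu_f\le k-j$ on its interior. If it lies in $\partial D^k$, then $\nu_f\le k-1-j$ there, and only one lift lies in $S$.

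We retriangulate the simplices $\sigma$ of $D^k$ in order of increasing dimension, and lift the new triangulations to $P$. At the same time we \emph{mark} one preimage $\tilde v$ of each vertex $v$, so that $i(\tilde v)=1$, $\tilde v\notin S$, and no edge has two marked ends.

Suppose that this has been done over $\partial\sigma$. For a vertex $v\in\partial\sigma$, the point $\tilde v$ lies in exactly one lift of $\sigma$, and that lift is admissible. Take it as the color of $v$. The coloring is proper, since no edge over $\partial\sigma$ has two marked ends. Extend it over $\sigma$ by Lemma \ref{lem:color}, with the admissible lifts of $\sigma$ as colors. For each new vertex, mark its preimage in the lift which is its color.

Finally, cone off the boundaries and mark the cone point of $S$. Every vertex $v$ of $\S^k$ now has one marked lift, and no two marked vertices are adjacent. The dual cells $U_v=D_{\tilde v}$ are therefore disjoint balls. The map $\hat f$ is a local homeomorphism at their points, and it maps $U_v$ homeomorphically onto $D_v$.

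\emph{Step 2: a connecting forest.} Call an edge of $\hat P$ \emph{free} if it has no marked end. A triangle contains either three free edges, or one free edge and one marked vertex. Form a graph whose nodes are the triangles, the free edges and the marked vertices, by joining each triangle to the free edges and marked vertices that it contains. Two triangles with a common edge share a free edge or a marked vertex. Since $P$ is connected, so is the graph. Choose a minimal subtree containing all marked vertices.

For each triangle $t$ in this tree, choose a point $p_t\in\inte D_t$. For each free edge $\epsilon$ in the tree, join the points $p_t$ of its neighbors in the tree by a star of arcs through $\inte D_\epsilon$. The union $Z$ of these stars is a forest. It meets the balls $U_v$ exactly at its endpoints, and contracting each $U_v$ to a point turns $Z\cup\bigcup_vU_v$ into a tree.

The image of the branch set has codimension at least two in the dual cells of edges and triangles. By general position, we may assume that $\hat f(Z)$ misses it. We may also assume that $\hat f$ is injective on $Z$ if $k\ge4$. If $k=3$, we allow finitely many transverse double points, lying in the interiors of arcs and of two-dimensional dual cells.

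\emph{Step 3: tubes.} Suppose first that $\hat f$ is injective on $Z$. Let $V$ be a thin regular neighborhood of $\hat f(Z)$, compatible with the dual cells, and let $\tilde V$ be its lift around $Z$. Put
\[
	U=\tilde V\cup\bigcup_v\overline{U_v\setminus\hat f^{-1}V}.
\]
The set $\hat f(Z)$ meets $D_v$ only in $\partial D_v$. Removing a regular neighborhood of a subpolyhedron of the boundary from a ball leaves a ball. So the sets $\overline{U_v\setminus \hat f^{-1}V}$ are balls, as are the components of $\tilde V$. These balls meet in disjoint $(k-1)$-discs, one for each endpoint of $Z$, in the pattern of a tree. Hence $U$ is a ball.

If $k=3$, a double point lies on a wall between two cells. Near it, give one of the two tubes only its half on one side of the wall, and give the other tube only its half on the other side. Remove from the two cells exactly what the tubes now occupy. What is removed from a cell is still a regular neighborhood of a subpolyhedron of its boundary, and the notched tubes are still balls. So $U$ is again a ball.

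Property (i) is clear. At most $k+1$ of the cells $D_v$ meet at a point. Near $\hat f(Z)$ there are at most three cells and one tube, or two cells and two tubes. This gives (ii). The images of the pieces of $U$ cover $\S^k$ and have disjoint interiors. Since $\hat f$ is a local homeomorphism at the points of $U$, this gives (iii).
\end{proof}

The next lemma lets us delete $U$ without changing the manifold.

\begin{lemma}\label{lem:exch}
Let $U$ be a $k$-ball in the interior of a $k$-manifold $P$. Let $\varphi\colon U\to\S^k$ be a finite-to-one map such that each point of $\varphi(\inte U)$ has exactly one preimage. Put $Y=\S^k\setminus\varphi(\inte U)$, and let $P'$ be obtained by attaching $P\setminus\inte U$ to $Y$ along $\varphi|\partial U$. Then $P'$ is homeomorphic to $P$, by a homeomorphism which is the identity outside a small neighborhood of $U$.
\end{lemma}

\begin{proof}
Let $C$ and $C'$ be inner and outer collars of $\partial U$. The map $\varphi$ embeds the ball $\overline{U\setminus C}$ in $\S^k$. By Newman's theorem, the closure of the complement of its image is a ball. This closure is $C\cup_\varphi Y$, which is homeomorphic to $C'\cup_\varphi Y$. Thus $P'$ arises from $P$ by replacing the ball $U\cup C'$ with another ball.
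\end{proof}

\subsection{Making a cover generic}

\begin{lemma}\label{lem:gen}
The following hold for all $k,e\ge1$.
\begin{enumerate}
	\item[$(A_e)$] A generic cover of degree $e$ from a $(k-1)$-sphere to $\partial D^k$ extends to a generic cover of $D^k$ by a ball.
	\item[$(B_e)$] If a cover $f\colon P\to D^k$ is generic on $\partial P$ and has all local degrees at most $e$, then there is a generic cover $P\to D^k$ with the same boundary values.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $e$, for all $k$ at once. The statement $(A_1)$ holds by coning.

\emph{$(A_1),\dots,(A_e)$ imply $(B_e)$.} Make $f$ simplicial. We redefine $f$ over the dual cells $D_\sigma$ in order of increasing dimension, keeping it fixed on $\partial P$. Let $c=\dim D_\sigma\ge1$. The map already defined over $\partial D_\sigma$ is generic, since it is generic over each face. Each component of $f^{-1}D_\sigma$ is a ball whose boundary has degree at most $e$. So we can extend over each component by a generic cover.

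It remains to make the union of these covers generic. Add them one at a time. Let $f_1$ be the new cover and $f_2$ the union of the previous ones, and identify $D_\sigma$ with $D^c$. Choose a triangulation in which the sets $\{\nu_{f_1}\ge a\}$ are subcomplexes and $\partial D^c$ is full. Compose $f_1$ with a homeomorphism that moves the interior vertices slightly into general position. In the interior, $\{\nu_{f_1}\ge a\}\cap\{\nu_{f_2}\ge b\}$ then has codimension at least $a+b$. On the boundary this holds already. Since $\nu$ is additive, the union is generic.

\emph{$(B_{e-1})$ implies $(A_e)$.} Let $g\colon L\to\partial D^k$ be the given cover. If $e\le k$, then the cone on $g$ is generic. The case $k=2$ was treated above.

If $k=3$, then $g$ has simple branch points over distinct values. By the theorem of L\"uroth and Clebsch, such a cover of $\S^2$ by $\S^2$ is determined up to homeomorphisms by its degree; see \cite{BE2}. So $g$ is equivalent to the boundary of the cover of $D^3$ branched over $e-1$ trivial arcs with monodromies $(1\,2),(2\,3),\dots,(e-1\;e)$. That cover is generic, and its domain is a ball.

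Now let $e>k\ge4$. Remove from $L$ the preimage of a small unbranched ball, and apply Lemma \ref{lem:ball} in dimension $k-1$. We get a $(k-1)$-ball $U\subset L$ which satisfies (ii) and (iii) for $g$. In particular, $g$ is at most $k$-to-one on $U$.

Let $f$ be the cone on $g$, and let $U'$ be the part of the cone over $U$ which lies over $D'=\frac12D^k$. Regard $D'$ as one hemisphere of its double, and apply Lemma \ref{lem:exch} with $\varphi=f|U'$. Thus we delete $\inte U'$, identify the points of $\partial U'$ which have the same image, and glue in a second copy of $D'$ along $\partial D'$. The result is again a ball. Map the new copy of $D'$ by the identity, and use $f$ elsewhere. This is a cover of $D^k$ extending $g$.

Its local degree at the old cone point is $e-1$. A neighborhood of any other point where identifications were made consists of at most $k$ unbranched sheets, with $U'$ deleted and possibly the new copy of $D'$ added. So the local degree there is at most $k$. At all other points it is at most $k-1$, since $g$ is generic. All local degrees are therefore at most $e-1$, and $(B_{e-1})$ applies.
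\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Let $k\ge3$. We begin with a form of Alexander's construction \cite{Al}. Extend $g$ as a product over a collar of $\partial W$, onto a collar of $\partial D^k$. By general position, extend it further to a map $G$ which sends the rest of $W$ into $\inte D^k$ and is linear and injective on each simplex of some triangulation. If $G$ reverses orientation on a $k$-simplex $\sigma$, replace $G|\sigma$ by an orientation preserving homeomorphism onto $\S^k\setminus\inte G(\sigma)$ with the same boundary values.

If $m$ simplices are changed, then the preimage of $\S^k\setminus D^k$ consists of $m$ open balls. Let $W_m$ be $W$ minus these balls. We obtain a cover $f\colon W_m\to D^k$ of degree $d+m$. It equals $g$ on $\partial W$ and has degree one on each new boundary sphere. By Lemma \ref{lem:gen}, we may take it to be generic.

Suppose that $m\ge1$, so that $d+m\ge k+1$. Apply Lemma \ref{lem:ball} to one of the new spheres, and then Lemma \ref{lem:exch} with $\varphi=\hat f|U$. Here $Y=\hat f(\partial U)$. So we delete $\inte U$ and identify the points of $\partial U$ with the same image, and $\hat f$ induces a map on the resulting space. This space is homeomorphic to $\hat W_m$. The induced map is unchanged near the other cone points, and it preserves orientation on all $k$-simplices.

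Remove the preimage of a small cone neighborhood of the cone point of $\S^k$. What remains is a cover $W_{m-1}\to D^k$ with the same boundary values on the remaining boundary components. Make it generic by Lemma \ref{lem:gen}, and repeat until $m=0$.
\end{proof}

\section{Dissections into handlebodies}

Let $M$ and $N$ be closed, with the piecewise linear structures given by smooth triangulations. A \emph{handlebody} is a ball with $1$-handles attached.

Let $L$ be a triangulation of $N$. A \emph{dissection} of $M$ is a covering by compact polyhedra $M_v$, indexed by the vertices of $L$, which is locally modeled on the dual cells of $L$. That is, each point of $M$ has a neighborhood which is homeomorphic to an open subset of $N$, by a map under which each $M_v$ corresponds to $D_v$. For a simplex $\sigma$ of $L$, the \emph{face} $M_\sigma=\bigcap_{v\in\sigma}M_v$ is a manifold of dimension $n-\dim\sigma$. Its boundary is the union of the faces $M_\tau$ with $\tau\supsetneq\sigma$. We call $M_\sigma$ a $k$-face if its dimension is $k$; it need not be connected.

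An ordering of the vertices of $\sigma$ coorients both $M_\sigma$ and $D_\sigma$. We use this to orient them compatibly. In particular, each point of a $0$-face has a sign.

A map $f\colon M\to N$ is \emph{carried} by the dissection if $f(M_\sigma)\subset D_\sigma$ for all $\sigma$. Such maps exist, since the dual cells are contractible. All of them are homotopic to the map into $L$ defined by a partition of unity subordinate to small neighborhoods of the sets $M_v$.

\begin{prop}\label{prop:diss}
Let $F$ be as in Theorem \ref{thm:main}. Then there is a dissection, carrying maps homotopic to $F$, with the following properties.
\begin{itemize}
	\item Each $0$-face consists of $d$ positive points.
	\item Each $1$-face consists of $d$ arcs, each joining its two $0$-faces.
	\item Each face of dimension at least two is a connected handlebody.
\end{itemize}
\end{prop}

\begin{proof}
By general position, $F$ is homotopic to a map which is simplicial for suitable triangulations and injective on each simplex. The preimages of the cells $D_v$ form a dissection whose faces are disjoint unions of balls. The signs in each $0$-face add up to $d$.

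\emph{The moves.} Let $M_\tau$ be a face of dimension one or two, and let $\tau*v$ be a simplex with one more vertex. Let $a$ be an arc properly embedded in $M_\tau$, with both ends in the interior of $M_{\tau*v}$. Take a thin regular neighborhood of $a$ in $\overline{M\setminus M_v}$ on which the dissection is a product along $a$. Transfer this neighborhood to $M_v$. The result is again a dissection. Its homotopy class is the same, since near $a$ the old and new partitions of unity both map into $\tau*v$.

The faces change as follows, up to homeomorphism.
\begin{itemize}
	\item If $\emptyset\ne\rho\subsetneq\tau$, then $a\subset\partial M_\rho$, and $M_\rho$ is unchanged.
	\item If $\rho\subsetneq\tau$, with $\rho=\emptyset$ allowed, then $M_{\rho*v}$ gains a $1$-handle, attached at the ends of $a$.
	\item If $\dim M_\tau=1$, then $a$ disappears from $M_\tau$. Its ends, which have opposite signs, disappear from $M_{\tau*v}$. We call this a \emph{cancellation}.
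	\item If $\dim M_\tau=2$, then $M_\tau$ is cut along $a$, and the $1$-face $M_{\tau*v}$ undergoes an oriented surgery at the ends of $a$. We call this a \emph{band move}.
\end{itemize}
No other face changes. Note that a $1$-face lies in $n\ge3$ two-dimensional faces. A band move cuts one of these and adds a band to each of the others.

After any sequence of moves, the faces of dimension at least three are disjoint unions of handlebodies, and the signs in each $0$-face add up to $d$. Let $X$ be the union of the faces of dimension at most two. A handlebody of dimension $k$ is obtained from its boundary by attaching cells of dimensions $k-1$ and $k$. Hence $X$ is connected, and $\pi_1(X)\to\pi_1(M)$ is onto.

\emph{Step 1: connecting the $2$-faces.} The argument is a variant of Stallings folding \cite{St}. Among the dissections obtainable by moves, choose one for which the total number of components of $2$-faces is least. Let $E$ be a $1$-face, and let $G$ and $G'$ be $2$-faces containing it. We claim that points $x,x'\in E$ which lie in one component of $G$ also lie in one component of $G'$.

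Suppose not. We may take $x,x'$ in the interior of $E$. Make a band move along an arc in $G$ from $x$ to $x'$. This joins two components of $G'$, and it adds a band to a third $2$-face $G''$ containing $E$. Make a second band move along the cocore of this band. It restores $G''$, and it reconnects the two sides of the cut in $G$. All other $2$-faces only gain bands. The number of components has decreased, a contradiction.

On a face of dimension at most two, call two points equivalent if they lie in one component of a $2$-face containing that face. By the claim, the choice of the $2$-face does not matter. For a $0$-face, we use here that any two $2$-faces containing it are linked by a chain in which neighbors share a $1$-face containing it. The intersection of a class with a subface is empty or is a single class.

Define the degree of a class as the sum of the signs of its points in a $0$-face of its face. This does not depend on the $0$-face, since the boundary of an oriented $1$-manifold has total sign zero. Classes that meet have the same degree. As $X$ is connected, all classes have the same degree, and it is nonzero because $d\ne0$. Hence every class meets every subface of its face.

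Take one copy of $D_\sigma$ for each class in $M_\sigma$, and glue these copies according to the incidences of the classes. By what we have shown, this is a connected covering space of the dual $2$-skeleton of $N$. The restriction to $X$ of a carried map lifts to it. Since $\pi_1(X)\to\pi_1(N)$ is onto, the covering has one sheet. Thus every $2$-face is connected.

\emph{Step 2: the $0$-faces and $1$-faces.} Among the obtainable dissections with connected $2$-faces, choose one with the fewest points in $0$-faces, and then with the fewest circles in $1$-faces. Cancellations keep the $2$-faces connected. So do band moves along arcs that join different boundary circles of a $2$-face.

No arc of a $1$-face has both ends in the same $0$-face, since it could be cancelled. Hence the two ends of each arc have the same sign, and the sign is constant along each boundary circle of a $2$-face.

Suppose that there is a negative point. Since $d>0$, some $1$-face contains both a positive and a negative arc. These lie on different boundary circles of an adjacent $2$-face. A band move between them produces an arc with both ends in the same $0$-face. Cancelling this arc contradicts minimality. So each $0$-face consists of $d$ positive points.

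If a $1$-face contained a circle, a band move in an adjacent $2$-face would merge the circle with one of the $d$ arcs. This also contradicts minimality.

Finally, we show by induction that each face of dimension $k\ge3$ is connected. Its $(k-1)$-faces are connected. Two of them meet whenever the corresponding dual cells do, since no face is empty. So its boundary is connected. Each of its components is a handlebody and has nonempty boundary, so there is only one component.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}

It remains to estimate the effect of collapsing a graph. We give polyhedra piecewise flat metrics. Piecewise linear homeomorphisms of compact polyhedra and smooth triangulations of closed manifolds are bilipschitz, so these choices do not matter.

\begin{lemma}\label{lem:collapse}
Let $W$ be a $k$-dimensional handlebody, $k\ge2$, and let $\Gamma\subset\inte W$ be a connected graph of which $W$ is a regular neighborhood. Let $g\colon\partial W\to\partial D^k$ be Lipschitz, with $J_g>0$ almost everywhere. Then $g$ has a Lipschitz extension $f\colon W\to D^k$ with the following properties.
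\begin{itemize}
	\item We have $J_f>0$ almost everywhere. If $0<q<k-1$ and $J_g^{-q}\in L^1$, then $J_f^{-q}\in L^1$.
	\item We have $f^{-1}\{0\}=\Gamma$ and $f^{-1}\partial D^k=\partial W$. For $z\in\partial D^k$ and $0<t\le1$, the fiber $f^{-1}\{tz\}$ is homeomorphic to $g^{-1}\{z\}$.
\end{itemize}
\end{lemma}

\begin{proof}
By uniqueness of regular neighborhoods, we may take the following model for $W$. Let $\Gamma$ be a full subcomplex in the interior of a triangulated $k$-manifold. Each $k$-simplex meeting $\Gamma$ is a join $\alpha*\beta$, where $\alpha\subset\Gamma$ has dimension $j\in\{0,1\}$ and $\beta$ is disjoint from $\Gamma$. The part of $W$ in this simplex consists of the points
\[
	\Psi(x,t)=\Bigl(1-\frac t2\Bigr)a+\frac t2\,b,\qquad a\in\alpha,\quad b\in\beta,\quad 0\le t\le1,
\]
where $x=(a+b)/2$ ranges over the part of $\partial W$ in the simplex. The map $\Psi$ is a homeomorphism of $\partial W\times(0,1]$ onto $W\setminus\Gamma$. Define
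\[
	f(\Psi(x,t))=t\,g(x).
\]
This map is continuous, and it has the stated fibers.

On each simplex, $t$ is an affine function of the point $\Psi(x,t)$, and the derivative of $x$ with respect to this point is at most $C/t$. Hence $f$ is Lipschitz.

The Jacobian of $\Psi$ is comparable to $t^{\dim\beta}=t^{k-1-j}$. The Jacobian of $(z,t)\mapsto tz$ on $\partial D^k\times(0,1]$ is $t^{k-1}$. So $J_f(\Psi(x,t))$ is comparable to $t^jJ_g(x)$, and
\[
	\int_WJ_f^{-q}\le C\int_{\partial W}J_g^{-q}\;\int_0^1\bigl(t^{k-1}+t^{k-2-q}\bigr)\,dt .
\]
The last integral is finite for $q<k-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the dissection of Proposition \ref{prop:diss}. We define maps $f\colon M_\sigma\to D_\sigma$ with $f^{-1}\partial D_\sigma=\partial M_\sigma$, by induction on $k=\dim M_\sigma$.

For $k\le1$, map each component homeomorphically onto $D_\sigma$. For $2\le k\le d$, the map on $\partial M_\sigma$ is a generic cover of degree $d$, and we extend it by Proposition \ref{prop:ext}. For $k>d$, we identify $D_\sigma$ with $D^k$ and extend by Lemma \ref{lem:collapse}. In this case $k-1\ge d$, so the integrability of $J_f^{-q}$ is preserved for every $q<d$.

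The resulting map is carried by the dissection, so it is homotopic to $F$. It is Lipschitz, with $J_f>0$ almost everywhere and $J_f^{-q}\in L^1$ for all $q<d$. Since $K_f\le C/J_f$, we also have $K_f\in L^p$ for all $p<d$.

Over the cells of dimension at most $d$, each fiber has at most $d$ points. In a cell of dimension $k>d$, the fiber over the center is a connected graph, and every other fiber is a copy of a fiber over the boundary. By induction, the points of this cell with an infinite fiber lie in a polyhedron of dimension at most $k-d-1$. If $d\ge n$, then no collapse occurs, and $f$ is a cover.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
Every closed $M$ has maps to $\S^n$ of every degree, and these are $\pi_1$-surjective. So Theorem \ref{thm:main} gives all the existence claims.

Let $f\colon\T^n\to\S^n$ be Lipschitz, with $J_f>0$ almost everywhere and $J_f^{-q}\in L^1$. Its degree $d$ is positive. If $d\le q$, then Theorem \ref{thm:obs}(a) with $s=\infty$ gives $n\le d$. Hence $d\ge\min(\lfloor q\rfloor+1,n)$.

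For the second claim, put $m=\lfloor p\rfloor+1$ and $k=n/m$. We may assume that $m\ge2$. Then $(n-k)/k=m-1\le p$ and $\ell_k(\T^n)=m$. Theorem \ref{thm:obs}(b) gives $d\ge m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
Put $U=f^{-1}B$. In both cases $J_f>0$ almost everywhere, so each component of $U$ is mapped properly to $B$ with positive degree. Hence $U$ is connected. Theorem \ref{thm:obs} gives $\ell_k(U)\le1$, with $k=1$ in the first case. The pairing of $H^j(U;\R)$ with $H^{n-j}_c(U;\R)$ therefore vanishes for $k\le j\le n-k$. By Poincar\'e duality, $H^j(U;\R)=0$ for these $j$, and so $H_j(U;\R)=0$. Finally, $H_n(U;\R)=0$ since $U$ is not compact.
\end{proof}

\section{An example in three dimensions}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Write the domain sphere $\S^3$ as a union of two solid tori with common boundary $T$. Write the target sphere $\S^3$ as a union of two balls with common boundary $\S^2$.

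Divide $T$ into a disc and a punctured torus. Map the disc by an orientation preserving piecewise linear homeomorphism onto one hemisphere of $\S^2$. Extend over the punctured torus, onto the other hemisphere, by Lemma \ref{lem:collapse} with $k=2$. This gives a monotone Lipschitz map $g\colon T\to\S^2$ with $J_g^{-q}\in L^1$ for all $0<q<1$.

Extend $g$ over each solid torus, onto the corresponding ball, by Lemma \ref{lem:collapse} with $k=3$ and with $\Gamma$ the core circle. We obtain a monotone Lipschitz surjection $f\colon\S^3\to\S^3$ with $J_f>0$ almost everywhere and $J_f^{-q}\in L^1$ for all $0<q<1$. The two core circles are fibers of $f$.

Finally, remove from the target a point with a single preimage, and remove that preimage from the domain. Stereographic projections turn $f$ into the required map $h$.
\end{proof}

\end{document}
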